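\documentclass[12pt]{amsart}
\usepackage[centering]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sy}{\mathbb S}
\newcommand{\B}{\mathbb B}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\G}{\mathbf G}
\newcommand{\T}{\mathbf T}
\newcommand{\p}{\partial}
\newcommand{\rf}{\mathsf r}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title[Determining an anisotropic hyperelastic body]{Determining an anisotropic hyperelastic body from local measurements of nonlinear waves}
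\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the response of a three-dimensional hyperelastic body to small forces, applied and observed in an arbitrarily small open set, determines its density, its stiffness tensor and all its higher order elastic constants. The density and the stiffness tensor are arbitrary smooth positive fields: we assume no material symmetry, no genericity and nothing about the rays, and there is no gauge freedom. We do assume that the nonlinearity is non-degenerate. For every stiffness tensor, this holds for almost all constants of orders three and four. The proof uses the interaction of waves belonging to one simple mode, and replaces unique continuation by a nonlinear form of reciprocity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and overview}

This paper solves an inverse problem for nonlinear elastic waves in an inhomogeneous body with arbitrary anisotropy. Forces are applied and displacements are recorded in one small set, and the material is recovered in the whole body.

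Our starting point is the way in which Chen, Lassas, Oksanen and Paternain \cite{CLOP} recover a Higgs field. They send two waves through a channel in which their system behaves like a scalar equation, use these to turn a third wave around at a chosen point, and read off the unknown field from its effect along the broken ray. In elasticity a simple eigenvalue of the acoustic tensor provides such a channel. The part of the Higgs field is played by the strain of an additional, slowly varying wave. Measuring that strain amounts to placing a sensor in the unknown part of the body.

\subsection{The equations of nonlinear elasticity}

Let $\Omega\subset\R^3$ be a bounded connected open set with smooth boundary. We write $\Sy$ for the space of real symmetric $3\times3$ matrices, $a\odot k$ for the symmetric part of $a\otimes k$, and $\nabla^sv$ for the symmetric part of $\nabla v=(\p_jv_i)$. A \emph{medium} is a pair $(\rho,W)$, where
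\begin{itemize}
\item the density $\rho\in C^\infty(\overline\Omega)$ is positive;
\item the stored energy $W\in C^\infty(\overline\Omega\times\Sy)$ has the Taylor series
\[
W(x,E)\sim\sum_{m\ge2}\frac1{m!}\,c^{(m)}(x)(E,\dots,E),
\]
where $c^{(m)}(x)$ is a symmetric $m$-linear form on $\Sy$;
\item the stiffness tensor $c=c^{(2)}$ is positive definite on $\Sy$ at every point.
\end{itemize}
A displacement gradient $G$ has the strain $E(G)=\frac12(G+G^T+G^TG)$. We put $\W(x,G)=W(x,E(G))$ and $C_m=\p_G^m\W$. The displacement of the clamped body under a force $f$ solves
\begin{equation}\label{eq:main}
\rho\,\p_t^2u-\dv\p_G\W(x,\nabla u)=f,\qquad u|_{\R\times\p\Omega}=0,\qquad u=0\ \text{ for } t\ll0.
\end{equation}
At $(x,G)$, the acoustic tensor $\Gamma$ and the symbol $P$ of the linearized equation are given by
\[
a\cdot\Gamma(k)a'=C_2(a\otimes k,a'\otimes k),\qquad P(\xi)=\Gamma(k)-\rho\,\omega^2I,\qquad \xi=(\omega,k)\in\R^{1+3}.
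\]

A \emph{mode} at $x$ is a vector $k_0\neq0$ together with a simple eigenvalue of $\Gamma(k_0)$ at $(x,0)$. Every point has a mode, by Lemma~\ref{lem:modes} below. The eigenvalue and a unit eigenvector continue to smooth functions $\lambda$ and $p$ near $(x,0,k_0)$, analytic in $k$. We extend both to $k$ near $-k_0$ as even functions, and set
\[
\varpi=(\lambda/\rho)^{1/2},\qquad H(\omega,k)=\lambda(k)-\rho\,\omega^2 .
\]
Replacing $I+G$ by $O(I+G)$, with $O$ a rotation, conjugates $\Gamma$ by $O$. Hence $\lambda$ and $\varpi$ depend on $G$ only through $E(G)$.

Two quantities describe the nonlinear behaviour of a mode. The first is
\[
\sigma(k)=\p_E\lambda|_{E=0}\in\Sy,\qquad\text{so that}\qquad \sigma(k):G=C_3(p\otimes k,p\otimes k,G).
\]
It measures how the wave speed changes under strain. Up to a scalar factor it is the Gr\"uneisen tensor of the mode \cite{Br}.

The second is the coefficient of four-wave interaction. A \emph{quartet} consists of four covectors
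\begin{align*}
\xi_1&=(\varpi(k_1),k_1),&\xi_2&=(\varpi(k_2),-k_2),\\
\xi_3&=-(\varpi(k_3),k_3),&\xi_4&=-(\varpi(k_4),-k_4),
\end{align*}
with all $k_j$ near $k_0$ and $\xi_1+\xi_2+\xi_3+\xi_4=0$. Since $k\cdot\nabla\varpi=\varpi>0$, the implicit function theorem shows that the quartets form an analytic manifold of dimension eight, with coordinates $(k_1,k_2,k_3/|k_3|)$. We let these range over a small connected neighbourhood of $(k_0,k_0,k_0/|k_0|)$. Write $\xi_j=(\omega_j,q_j)$ and $m_j=p(q_j)\otimes q_j$, and define $n_{ij}\in\R^3$ by
\[
n_{ij}\cdot a=C_3\big(m_i,m_j,a\otimes(q_i+q_j)\big).
\]
The interaction coefficient is
\begin{equation}\label{eq:A}
\A=C_4(m_1,m_2,m_3,m_4)+\sum n_{ij}\cdot P(\xi_i+\xi_j)^{-1}n_{i'j'},
\end{equation}
the sum being over the three splittings of $\{1,2,3,4\}$ into pairs $\{i,j\}$, $\{i',j'\}$. It is a quotient of analytic functions on the manifold of quartets.

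Finally, a \emph{boost} is a linear map $Z(\omega,k)=(b\cdot k,\omega b')$ with $b,b'\in\R^3$. We regard it as a vector field, so that
\begin{equation}\label{eq:ZH}
ZH=\omega\,(b'\cdot\nabla\lambda-2\rho\,b\cdot k).
\end{equation}
If $ZH=0$, then $Z$ acts on quartets.

\begin{definition}\label{def:nd}
A mode at $x$ is \emph{non-degenerate} if, at $(x,0)$,
\begin{enumerate}
\item[(N1)] the tensors $\sigma(k)$, with $k$ near $k_0$, span $\Sy$;
\item[(N2)] $\A$ does not vanish identically, and neither does $Z\A$ for any boost $Z\ne0$ with $ZH=0$.
\end{enumerate}
A medium is \emph{non-degenerate} if every $x_0\in\Omega$ has a mode whose continuation is non-degenerate on a dense subset of some neighbourhood of $x_0$.
\end{definition}

Condition (N1) says that no infinitesimal strain leaves the speed of the mode unchanged in all directions. It is the counterpart of the condition in \cite{CLOP} that the representation be fully charged.

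\subsection{The inverse problem}

Let $\mho\subset\Omega$ be a non-empty open set. By a \emph{source in} an open set $\cO\subset\Omega$ we mean a vector field in $C_c^\infty(\R\times\cO)$. Given a source $f$ and $T\in\R$, equation \eqref{eq:main} with the force $\epsilon f$ has a unique smooth solution for $t\le T$ when $\epsilon$ is small. This solution has an asymptotic expansion in powers of $\epsilon$, obtained by solving the equation order by order. These are standard consequences of the energy method \cite{DH}.

The source-to-solution map $\mathbf L$ takes a force in $\mho$ to the restriction of $u$ to $\mho$. For two media, $\mathbf L=\tilde{\mathbf L}$ means that, for each source $f$ in $\mho$ and each $T$, the solutions with force $\epsilon f$ agree in $(-\infty,T]\times\mho$ for all small $\epsilon$. Only the expansions in $\epsilon$ will be used.

\begin{theorem}\label{thm:main}
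Let $(\rho,W)$ and $(\tilde\rho,\tilde W)$ be media in $\Omega$, and suppose that the first one is non-degenerate. If $\mathbf L=\tilde{\mathbf L}$, then
\[
\rho=\tilde\rho\qquad\text{and}\qquad c^{(m)}=\tilde c^{(m)}\quad\text{in $\Omega$ for all } m\ge2.
\]
In particular $W=\tilde W$ if both are analytic in $E$.
\end{theorem}

The next theorem shows that the hypothesis places no restriction on $\rho$ and $c$. It also simplifies the hypothesis in the usual situation where pressure waves are strictly faster than shear waves.

\begin{theorem}\label{thm:nd}
Let $(\rho,W)$ be any medium.
\begin{enumerate}
\item[(i)] The medium $(\rho,W+w_3+w_4)$ is non-degenerate for Lebesgue almost every pair consisting of a cubic form $w_3$ and a quartic form $w_4$ on $\Sy$.
\item[(ii)] Suppose that the largest eigenvalue of $\Gamma(k)$ at $(x,0)$ is simple for all $x\in\Omega$ and $k\ne0$. If its tensors $\sigma(k)$ span $\Sy$ for a dense set of points $x$, then $(\rho,W)$ is non-degenerate.
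\end{enumerate}
\end{theorem}

There is also a version for boundary measurements.

\begin{corollary}\label{cor:bdry}
Let $\Upsilon\subset\p\Omega$ be open. Suppose that $(\rho,W)$ is non-degenerate and has a non-degenerate mode at some point of $\Upsilon$, and that $(\tilde\rho,\tilde W)$ agrees with it to infinite order on $\Upsilon$. If, with $f=0$, small boundary displacements supported in $\Upsilon$ produce the same tractions on $\Upsilon$ in the two media on every finite time interval, then the conclusion of Theorem~\ref{thm:main} holds.
\end{corollary}

\begin{remark}\label{rem:iso}
For the isotropic energy
\[
W=\tfrac{\lambda_L}2(\tr E)^2+\mu_L\tr E^2+\tfrac{\mathsf A}3\tr E^3+\mathsf B\tr E\tr E^2+\tfrac{\mathsf C}3(\tr E)^3+O(|E|^4),
\]
pressure waves have
\[
\sigma(k)=(\lambda_L+2\mathsf B+2\mathsf C)|k|^2I+2(\lambda_L+3\mu_L+\mathsf A+2\mathsf B)\,k\otimes k.
\]
These tensors span $\Sy$ exactly when
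\[
\lambda_L+3\mu_L+\mathsf A+2\mathsf B\neq0,\qquad 5\lambda_L+6\mu_L+2\mathsf A+10\mathsf B+6\mathsf C\neq0 .
\]
This is always so when $\mathsf A=\mathsf B=\mathsf C=0$. Spanning is an open condition. Thus Theorem~\ref{thm:nd}(ii) also covers the anisotropic materials close to these, including transversely isotropic and orthorhombic ones, and bodies whose symmetry class changes from point to point.
\end{remark}

\begin{remark}
We do not know whether non-degeneracy can be dropped. It fails for John's harmonic material \cite{Jo} with $\mathsf A=-3\mu_L$, $\mathsf B=-\lambda_L/2$ and $\mathsf C=0$, for which $\sigma=0$. The proof uses arbitrarily long observation times, and it gives no conclusion from the linearized data alone.
\end{remark}

\subsection{Outline of the proof}

Call an open set \emph{matched} if the two media have the same data in it. We enlarge a matched set across one boundary point $x_0$ at a time.
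\begin{itemize}
\item In the frequency domain, the multiple linearizations of \eqref{eq:main} are symmetric functions of the sources and the receiver. We may therefore exchange these, and we may use several receivers at once.
\item We perturb the body by a background wave $u$. On this background we let four high frequency waves of one mode meet near $x_0$. Two of them are emitted from the matched set and two are received in it. The other modes, whose multiplicities may vary, enter only through $P^{-1}$ in \eqref{eq:A}.
\item The phase of the interaction gives the speed of the mode in the strained body, up to a diffeomorphism of space-time. Its amplitude and (N2) show that this diffeomorphism is purely spatial and independent of $u$.
\item By (N1), the strain in one medium is then a pointwise function of the strain in the other. Saint-Venant's compatibility condition forces both this function and the diffeomorphism to be the identity. Hence the background waves agree near $x_0$.
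\item Reciprocity turns these new receivers into sources. By induction on the number of such sources, a neighbourhood of $x_0$ can be added to the matched set.
\end{itemize}

\subsection{Comparison with existing literature}

The closest earlier results concern isotropic media. De Hoop, Uhlmann and Wang \cite{dHUW} analysed the interaction of two elastic waves and recovered $\mathsf A$ and $\mathsf B$. Uhlmann and Zhai \cite{UZ1,UZ2} recovered $\mathsf C$ and the density as well, under geometric assumptions such as a convex foliation or the absence of conjugate points. In \cite{UZ3} they assume only that the wave speeds are non-trapping, and obtain five of the six parameters, and generically the sixth. These papers use boundary data on a finite time interval. Johansson and Kian \cite{JK} treat certain anisotropic nonlinear laws that do not depend on position. We are not aware of an earlier uniqueness theorem for a general inhomogeneous anisotropic stored energy, or of one that allows every smooth stiffness tensor.

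For linear isotropic elasticity we refer to \cite{Ra,Zh} and to the recent global results \cite{OA,DDDZ}. In linear anisotropic elasticity, uniqueness has been proved for piecewise homogeneous media \cite{CNO}, for piecewise analytic media with symmetries \cite{dHNZ}, for a linearized problem \cite{LMOSZ}, and generically at the boundary \cite{ISSW}. The papers \cite{dHILS,dHILV,IS} study the Finsler geometry of pressure waves, its relation to the stiffness tensor, and the possible gauge freedoms. The results there that identify the tensor are generic in nature. Our argument does not recover $c$ from a slowness surface, and it uses no unique continuation theorem for the elastic system with variable coefficients.

Multiple linearization was introduced for wave equations by Kurylev, Lassas and Uhlmann \cite{KLU}. The use of three waves to produce broken rays comes from \cite{CLOP1}, and the restriction to a scalar channel from \cite{CLOP}. Feizmohammadi, Lassas and Oksanen \cite{FLO} recovered the conformal class of a Lorentzian metric from three-wave interactions, and Section~\ref{sec:break} is a local analogue of their result. Integral identities with oscillating solutions of the forward and backward equations appear, for example, in \cite{UZ1,HUZ}. The functions in Section~\ref{sec:trees} are classical versions of the generalized retarded functions of Araki and Ruelle \cite{Ar,Ru}. Lemma~\ref{lem:string} reflects the known projective invariance of the linear strain operator, see \cite{Ea}.

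\subsection{Structure of the paper}
\begin{itemize}
\item Section~\ref{sec:modes} is algebraic and proves Theorem~\ref{thm:nd}. Of its contents, only Lemma~\ref{lem:modes} is needed for Theorem~\ref{thm:main}.
\item Section~\ref{sec:lin} treats the multiple linearizations, reciprocity and matched sets.
\item Section~\ref{sec:speed} computes the interaction of four waves and recovers the wave speed in a strained body.
\item Section~\ref{sec:rec} recovers the displacement, and then proves Theorem~\ref{thm:main} and Corollary~\ref{cor:bdry}.
\end{itemize}

\section{Modes and their interactions}\label{sec:modes}

In this section all quantities are evaluated at a fixed point $(x,0)$.

\subsection{Existence of modes}

\begin{lemma}\label{lem:modes}
\begin{enumerate}
\item[(i)] A quadratic form on $\Sy$ that vanishes on all $a\odot k$ is zero.
\item[(ii)] Every point has a mode.
\item[(iii)] For any mode and any $\nu\ne0$, the function $\nu\cdot\nabla\varpi$ does not vanish identically on any open set.
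\end{enumerate}
\end{lemma}

\begin{proof}
(i) The tensors $a\odot k$ include all indefinite matrices of rank two. These form an open subset of the smooth part of the irreducible cubic hypersurface $\det=0$. So the form is divisible by $\det$.

(ii) Otherwise $\Gamma(k)$ is scalar for all $k$. Since $c(a\odot k,a\odot k)$ is symmetric in $a$ and $k$, it then equals $\mu|a|^2|k|^2$ for a constant $\mu>0$. By (i), $c(S,S)=\mu(2\tr S^2-(\tr S)^2)$, which is negative for $S=I$.

(iii) Otherwise the polynomial $z\mapsto\det(\Gamma(k+z\nu)-\lambda(k)I)$ vanishes identically for some $k$. Its leading coefficient is $\det\Gamma(\nu)>0$.
\end{proof}

\subsection{Generic constants of higher order}

\begin{proof}[Proof of Theorem~\ref{thm:nd}(i)]
Every point has a mode with rational $k_0$, and there are countably many modes with both $x$ and $k_0$ rational. It is therefore enough to show that a fixed mode is non-degenerate for almost all $(c^{(3)},c^{(4)})$.

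Put $e(k)=p(k)\odot k$. As $|p|=1$, the analytic map $e$ is at most four-to-one. Hence its differential is injective on an open dense set.

We have $\sigma(k):S=c^{(3)}(e(k),e(k),S)$ plus terms that depend only on $c$. For fixed $S\ne0$, the quadratic form $c^{(3)}(\cdot,\cdot,S)$ is arbitrary. Three components of $e$ are local coordinates somewhere, and their six pairwise products are linearly independent functions. Thus the condition that $\sigma(k):S=0$ for all $k$ confines $c^{(3)}$ to an affine subspace of codimension at least six. The condition is algebraic in $(S,c^{(3)})$, and $S$ ranges over a projective space of dimension five. Hence (N1) holds for almost every $c^{(3)}$.

Now fix $c^{(3)}$ and write $e_j=e(k_j)$. Then $\A=c^{(4)}(e_1,e_2,e_3,e_4)$ plus terms independent of $c^{(4)}$. So $\A$ vanishes identically only for $c^{(4)}$ in a proper affine subspace. By \eqref{eq:ZH}, a boost with $ZH=0$ is determined by $b'$, so these boosts form a space of dimension at most three. By the same dimension count as before, it remains to show that for each such $Z\ne0$ the linear map $c^{(4)}\mapsto Z\,c^{(4)}(e_1,e_2,e_3,e_4)$ has rank at least three.

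Regard the $e_j$ as linear forms on $\Sy$, and restrict to the quartets with $k_3=k_1$ and $k_4=k_2$. The rank is at least the dimension of the span $\mathcal V$ of the quartic forms
\[
Z(e_1^2e_2^2)=2e_1e_2\,(e_2\,Ze_1+e_1\,Ze_2).
\]
Here $Ze_1=\varpi\,de(b')$ and $e_1=de(k_1)$, and these are linearly independent for generic $k_1$. The displayed form is then non-zero whenever $e_2$ is not proportional to $e_1$. Choose such a $k_1$ so that, in addition, $e_1$ does not divide every element of $\mathcal V$. If $\dim\mathcal V\le2$, the elements divisible by $e_1$ are multiples of a single non-zero quartic form. That form is divisible by infinitely many non-proportional $e_2$, which is impossible.
\end{proof}

\subsection{Pressure waves}

Suppose now that the largest eigenvalue $\lambda(k)$ is simple for all $k\ne0$, and rescale so that $\rho=1$. Then $\lambda$ and a unit eigenvector $p$ are analytic on $\R^3\setminus0$. The choice of signs of $p$ affects only the sign of $\A$. We have $\lambda(q)\ge p(k)\cdot\Gamma(q)p(k)$, with equality at $q=k$, so the Hessian of $\lambda$ is positive definite. Thus $\varpi$ is a strictly convex norm whose Hessian at $k$ has kernel $\R k$.

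Let $\mathcal C=\{(\varpi(k),k):k\ne0\}$. The quartets form an open part of the analytic manifold
\[
\mathcal Q=\Big\{\xi_1,\xi_2,-\xi_3,-\xi_4\in\mathcal C:\ \sum\xi_j=0,\ \xi_1\text{ not parallel to }\xi_2\Big\}.
\]
This manifold is connected. Indeed, $\xi_1+\xi_2=(\omega,q)$ ranges over the convex set $\omega>\varpi(q)$, and the fibre is the square of the convex surface $\{k:\varpi(k)+\varpi(q-k)=\omega\}$. So (N2) can be tested anywhere on $\mathcal Q$.

Call $\kappa=(\omega,q)\ne0$ a \emph{shear covector} if $\omega^2$ is one of the two lower eigenvalues of $\Gamma(q)$. Call it \emph{regular} if the multiplicities of the eigenvalues are constant near $q$. This holds for an open dense set of $q$. Near a regular shear covector,
\begin{equation}\label{eq:pole}
P(\kappa)^{-1}=\frac{\Pi(q)}{\mu(q)-\omega^2}+\text{an analytic term},
\end{equation}
where $\mu$ is the eigenvalue in question and $\Pi$ is its spectral projection.

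Theorem~\ref{thm:nd}(ii) follows from the next two lemmas. The first says that (N2) holds if two pressure waves can generate a shear wave, and the second that (N1) forces this to happen.

\begin{lemma}\label{lem:conv}
Suppose that there are $\xi_1,-\xi_3\in\mathcal C$ such that $\kappa=\xi_1+\xi_3$ is a regular shear covector and $\Pi n_{13}\ne0$. Then \emph{(N2)} holds.
\end{lemma}

\begin{proof}
The covectors $\xi_1$ and $\xi_3$ are not parallel, so $\mathcal C$ has different tangent spaces at $\xi_1$ and $-\xi_3$. Hence the pairs $\xi_2,-\xi_4\in\mathcal C$ with $\xi_2+\xi_4=-\kappa$ form a surface near $(\xi_2,\xi_4)=(-\xi_3,-\xi_1)$. At that point $n_{24}=\pm n_{13}$, and $P(\xi_1+\xi_2)$ is negative definite. The surface has a tangent direction in which the frequency of $\xi_4$ is stationary. After a small move in that direction, $P(\xi_1+\xi_4)$ is positive definite.

Near the resulting point of $\mathcal Q$, the map $(\xi_j)\mapsto\xi_1+\xi_3=(\omega,q)$ is a submersion. By \eqref{eq:A} and \eqref{eq:pole}, $\A$ has a simple pole with non-zero residue along $\mu(q)=\omega^2$. In particular $\A$ is not identically zero.

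Suppose that $ZH=0$ and $Z\A=0$ with $Z\ne0$. Then $b'\ne0$. Since $Z\A$ has no double pole, $Z(\mu-\omega^2)=0$ on an open piece of $\mu=\omega^2$. So $b'\cdot\nabla\mu=2b\cdot q=b'\cdot\nabla\lambda$ on an open set. Thus $\lambda-\mu$ is a constant $g>0$ on a segment of a line $q+zb'$, which we may take to miss the origin. By analyticity, $\lambda-g$ is an eigenvalue of $\Gamma$ along the whole line. Dividing by $z^2$ and letting $z\to\infty$, we find that the largest eigenvalue of $\Gamma(b')$ is multiple. This is a contradiction.
\end{proof}

\begin{lemma}
If \emph{(N1)} holds, then so does the hypothesis of Lemma~\ref{lem:conv}.
\end{lemma}

\begin{proof}
Assume, on the contrary, that $\Pi n_{13}=0$ for all such pairs. By (N1) and analyticity, $\sigma(k)\ne0$ on an open dense set. Fix $k$ in this set with $\varpi(k)=1$, and put
\[
V=\nabla\varpi(k),\qquad\sigma=\sigma(k),\qquad M(q)=\Gamma(q)-(V\cdot q)^2I .
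\]

\emph{Step 1. If $q$ is real and not parallel to $k$, then $\sigma q\perp\ker M(q)$.}
We have $|V\cdot q|<\varpi(q)$, so $\kappa=(V\cdot q,q)$ is a shear covector if the kernel is non-trivial. The function $q\cdot\nabla\varpi$ has non-zero differential at $k$. Hence, for a regular shear covector $\kappa'=(\omega',q')$ near $\kappa$ and small $h>0$, the equation
\[
h^{-1}\big(\varpi(k'+hq')-\varpi(k')\big)=\omega'
\]
has a solution $k'$ that tends to $k$ as $(h,\kappa')\to(0,\kappa)$. The points of $\mathcal C$ over $k'+hq'$ and $k'$ differ by $h\kappa'$. Our assumption therefore gives
\[
C_3\big(p(k'+hq')\otimes(k'+hq'),\,p(k')\otimes k',\,r\otimes q'\big)=0,\qquad r\in\ker P(\kappa').
\]
In the limit we get $r\cdot\sigma q=0$ for every limit $r$ of such vectors. These limits span $\ker P(\kappa)=\ker M(q)$, as one sees from a convergent sequence of orthonormal eigenbases of $\Gamma(q')$.

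\emph{Step 2. A polynomial identity.}
Write $q=l+zk$ with $V\cdot l=0$, so that $V\cdot q=z$, and let $l\ne0$ be real. As $z\to\pm\infty$, the largest eigenvalue of $M$ tends to $Q(l)=\frac12\lambda''(k)(l,l)>0$, and the other two behave like negative multiples of $z^2$. So $\det M$ is a quartic in $z$ whose leading coefficient is a non-zero constant times $Q(l)$.

At $z=0$ the matrix $M$ is positive definite. Each of the two lower eigenvalues therefore vanishes at some $z>0$ and at some $z<0$. The order of a real zero of $\det M$ is at least the dimension of the kernel there. It follows that all zeros are real and that their orders equal these dimensions. Consequently $M^{-1}$ has simple poles, and each residue vanishes on the orthogonal complement of the kernel. By Step~1, $w=M^{-1}\sigma q$ is a polynomial in $z$.

By Gauss's lemma, $w$ becomes a polynomial in $(l,z)$ after multiplication by the content of $\det M\in\R[l][z]$. This content divides $Q$, which is irreducible over $\R$. It is not constant, because $w\ne0$ is homogeneous of degree $-1$. Hence, for a matrix $J\ne0$,
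\begin{equation}\label{eq:J}
Q\ \text{ divides }\det M,\qquad M(q)Jq=Q\,\sigma q .
\end{equation}

\emph{Step 3. The function $\lambda$ is a quadratic form.}
By \eqref{eq:J}, the complex surface $\det(\Gamma(q)-I)=0$ contains the two lines through $k$ given by $V\cdot q=1$, $Q=0$. Near $k$ this surface is $\lambda=1$, and the lines point in its two asymptotic directions. The same holds at all nearby real points of the surface, and so at nearby complex points by analytic continuation. The asymptotic curves thus form a net of straight lines.

Three lines of one family lie on a quadric, since this imposes nine linear conditions on ten coefficients. Each line of the other family meets all three, and so lies on the quadric as well. By analyticity, a non-zero polynomial of degree at most two vanishes on the whole real surface $\lambda=1$. As $\lambda$ is even and homogeneous of degree two, it is a quadratic form.

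\emph{Step 4. Contradiction with \emph{(N1)}.}
Now $Q=\lambda(q)-(V\cdot q)^2$. The polynomial matrix $D=\Gamma-\lambda I$ has generic rank two, and \eqref{eq:J} reads
\begin{equation}\label{eq:D}
D(q)Jq=Q\,(\sigma-J)q .
\end{equation}
The kernel of $D$ is generically spanned by a homogeneous polynomial vector $\pi(q)$ with coprime entries, which vanishes in only finitely many complex directions. The set $Q=0$ consists of the two planes through $k$ that are tangent to the complex cone $\lambda=0$. For a dense set of $k$, these planes contain none of those directions, and $D$ has generic rank two on each of them.

For such $k$, \eqref{eq:D} gives $Jq=g(q)\pi(q)$ on each plane, with $g$ holomorphic off the origin and homogeneous of degree $1-\deg\pi$. If $\deg\pi\ge2$, then $g=0$ and hence $J=0$, which is false. So $g$ is constant or linear on each plane. The two functions agree on the common line, and extend to one such function on $\C^3$. The linear map $Jq-g(q)\pi(q)$ vanishes on both planes, hence everywhere.

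Thus $DJq=0$, and \eqref{eq:D} gives $\sigma=J$. We conclude that $\sigma(k)q$ is parallel to $p(q)$ for all real $q\ne0$ and a dense set of $k$. Such tensors do not span $\Sy$.
\end{proof}

\section{Linearization of the elastic system}\label{sec:lin}

From now on a tilde marks objects that belong to the second medium. All pairings are bilinear, and multilinear maps are extended to complex arguments.

\subsection{Multiple linearizations and reciprocity}\label{sec:trees}

Let $L=-\dv c\,\nabla^s$ with Dirichlet conditions. Let $\G$ be the retarded solution operator of $\rho\p_t^2+L$; its transpose $\G^t$ is the advanced one. With $C_m$ evaluated at $G=0$, the \emph{formal solution} of \eqref{eq:main} is the power series in $f$ defined by
\[
u=\G\Big(f+\sum_{m\ge3}\frac1{(m-1)!}\dv C_m(\nabla u,\dots,\nabla u,\cdot)\Big).
\]
Take $f=\epsilon_1f_1+\dots+\epsilon_nf_n$ and iterate. Then $\langle f_0,\p_{\epsilon_1}\cdots\p_{\epsilon_n}u|_{\epsilon=0}\rangle$ is a sum over the trees with leaves $0,\dots,n$ whose inner vertices have valence at least three. The leaf $j$ carries $f_j$, each edge carries $\G$ directed towards the leaf $0$, and a vertex of valence $m$ carries the symmetric form
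\[
(v_1,\dots,v_m)\mapsto-\int C_m(\nabla v_1,\dots,\nabla v_m).
\]
No boundary terms arise, since the fields on the edges vanish on $\p\Omega$.

A \emph{weight} is a vector $\gamma=(\gamma_0,\dots,\gamma_n)\in\R^{n+1}$ with sum zero, none of whose proper non-empty partial sums is zero. Define $\T^\gamma(f_0,\dots,f_n)$ by the same sum over trees, with each edge now directed from the side of positive total weight to the side of negative total weight. If $\gamma_1,\dots,\gamma_n>0$, this is the $n$-fold linearization above. Convergence in general is checked in the next proof.

\begin{lemma}\label{lem:recip}
Let $\cO_0,\dots,\cO_n\subset\Omega$ be open. If, for one weight $\gamma$, we have $\T^\gamma=\tilde\T^\gamma$ on all tuples of sources $f_j$ in $\cO_j$, then the same is true for every weight.
\end{lemma}

\begin{proof}
The resolvent $R(s)=(L+\rho s^2)^{-1}$ is meromorphic on $\C$, with poles in $i\R\setminus0$, and $R(s)=R(-s)=R(s)^t$. On a line $\operatorname{Re}s=a\ne0$ it is polynomially bounded in every Sobolev norm, together with its derivatives in $s$. This follows from the spectral theorem and elliptic regularity. Under the Laplace transform $\hat f(s)=\int e^{-st}f\,dt$, it therefore defines an operator on the weighted Schwartz space $e^{at}\mathscr S(\R;C^\infty(\overline\Omega))$. This operator is $\G$ if $a>0$ and $\G^t$ if $a<0$.

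Products add the exponents $a$. Assigning to $f_j$ the exponent $\gamma_j$, we see that $\T^\gamma$ is well defined and that
\begin{equation}\label{eq:laplace}
\T^\gamma(f_0,\dots,f_n)=\frac1{(2\pi i)^n}\int_{\operatorname{Re}s=\gamma}\hat\T\big(s;\hat f_0(s_0),\dots,\hat f_n(s_n)\big)\,ds_1\cdots ds_n,
\end{equation}
where $s_0+\dots+s_n=0$. Here $\hat\T$ is the sum over trees in which the vertices are integrated over $\Omega$ and an edge carries $R(s')$, with $s'$ the sum of the $s_j$ on one of its sides. As $R$ is even and symmetric, the side does not matter. So $\hat\T$ is a meromorphic function on the hyperplane $\sum s_j=0$, and it does not depend on $\gamma$.

Take $f_j=\chi_j(t-t_j)g_j(x)$ with $g_j\in C_c^\infty(\cO_j)$. By uniqueness for the Fourier transform in $(t_1,\dots,t_n)$, the hypothesis implies that the functions $\hat\T(s;g_0,\dots,g_n)$ of the two media agree on $\operatorname{Re}s=\gamma$. Hence they agree identically, and \eqref{eq:laplace} gives the claim.
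\end{proof}

\subsection{Matched sets}

We call an open set $\cO\subset\Omega$ \emph{matched} if $\T^\gamma=\tilde\T^\gamma$ for all $n$, all weights and all sources in $\cO$. By Lemma~\ref{lem:recip}, $\mho$ is matched if $\mathbf L=\tilde{\mathbf L}$.

\begin{lemma}\label{lem:matched}
In a matched set, $\rho=\tilde\rho$ and $c^{(m)}=\tilde c^{(m)}$ for all $m$.
\end{lemma}

\begin{proof}
For $v\in C_c^\infty(\R\times\cO)$, let $F$ be the formal series obtained by inserting $u=\epsilon v$ in the left-hand side of \eqref{eq:main}. Its coefficients are sources in $\cO$, so the formal solution $\tilde u$ with force $F$ equals $\epsilon v$ in $\R\times\cO$. Thus the left-hand sides for the two media agree on $\epsilon v$ to all orders.

The first order gives $\rho=\tilde\rho$. Suppose that $c^{(l)}=\tilde c^{(l)}$ for $l<m$, and put $w=c^{(m)}-\tilde c^{(m)}$. The order $m-1$ gives $\dv w(\nabla^sv,\dots,\nabla^sv,\cdot)=0$. At a given point, keep $\nabla^sv=S$ fixed and add $a\otimes k\otimes k$ to the second derivative of $v$. This yields $w(S,\dots,S,a\odot k,a\odot k)=0$. By Lemma~\ref{lem:modes}(i), $w=0$.
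\end{proof}

\subsection{Linear waves with prescribed jets}

\begin{lemma}\label{lem:jets}
Let $\B$ be an open ball with $\overline\B\subset\Omega$, and let $x_0\in\p\B$. There are finitely many sources $f$ in $\B$ such that, for every $x$ near $x_0$, the spatial $3$-jets of the fields $(\G f)(0,\cdot)$ at $x$ span all $3$-jets.
\end{lemma}

\begin{proof}
By continuity it suffices to consider $x=x_0$. If the claim fails, a non-zero vector valued distribution $h$ supported at $x_0$ annihilates $(\G f)(0,\cdot)$ for all sources $f$ in $\B$. By time translation and the Laplace transform, $R(s)h=0$ in $\B$. Expanding at $s=0$ shows that
\[
w=(L^{-1}\rho)^{n-1}L^{-1}h
\]
vanishes in $\B$ for all $n\ge1$.

Write $h=h(D)\delta_{x_0}$, where the polynomial $h(k)$ has leading part $h_m\ne0$ of degree $m$, and take $2n>m$. Near $x_0$, the distribution $w$ is a classical pseudodifferential operator applied to $\delta_{x_0}$. Its principal symbol at $x_0$ is a positive multiple of $g(k)=\Gamma(k)^{-n}h_m(k)$. Hence, for $|\alpha|=2n$, the distributions $r^{3+m}(\p^\alpha w)(x_0+r\,\cdot)$ converge as $r\to0$ to a non-zero multiple of the inverse Fourier transform of $k^\alpha g(k)$.

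The limit vanishes in a half-space. Off the origin it solves an elliptic system with constant coefficients, so it is analytic there. It is therefore supported at the origin, and $k^\alpha g$ is a polynomial. Taking $k^\alpha$ to be powers of two different coordinates shows that $g$ is a polynomial. But $g$ is non-zero and homogeneous of negative degree.
\end{proof}

\section{Recovery of the wave speed in a strained body}\label{sec:speed}

In this section and in Section~\ref{sec:strain} we fix a matched open ball $\B$ with $\overline\B\subset\Omega$, a point $x_0\in\p\B$, and a mode at $x_0$ as in Definition~\ref{def:nd}. By Lemma~\ref{lem:matched} the densities and elastic constants of the two media agree on $\overline\B$. In particular the mode is also a mode of the second medium.

Let $F=\sum_{a\ge1}\epsilon^aF_a$ be a finite sum with real sources $F_a$ in $\Omega$, and let $N\ge1$. We call $(F,N)$ \emph{admissible} if $\T^\gamma=\tilde\T^\gamma$, for all weights, on every tuple that consists of one or more sources in $\B$ and of $F_{a_1},\dots,F_{a_n}$ with $a_1+\dots+a_n<N$. This is so for every $N$ if all the $F_a$ are sources in $\B$.

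We write $\equiv$ for equality of Taylor expansions at $\epsilon=0$ modulo $\epsilon^N$. Congruences between smooth functions may be differentiated in the other variables. Let $u$ and $\tilde u$ be the formal solutions with force $F$, truncated after the order $N-1$, and let $E$ and $\tilde E$ be their strains. If $(F,N)$ is admissible, then $u\equiv\tilde u$ on $\R\times\overline\B$.

\begin{proposition}\label{prop:speed}
There are a ball $U$ centred at $x_0$, a non-empty open set $K$ of wave vectors near $k_0$, and a diffeomorphism $\psi$ from $U$ onto an open subset of $\Omega$ with $\psi=\mathrm{id}$ on $U\cap\B$, such that for every admissible $(F,N)$
\begin{equation}\label{eq:speed}
\varpi\big(x,E(t,x),k\big)\equiv\tilde\varpi\big(\psi(x),\tilde E(t,\psi(x)),d\psi(x)^{-T}k\big)\qquad\text{on }\R\times U\times K .
\end{equation}
\end{proposition}

In the proof we write $y=(t,x)$ and work near $y_0=(t_0,x_0)$, where $t_0$ is arbitrary. The quantities $C_m$, $P$, $H$, $p$ and $\A$ are now evaluated at $G=\nabla u(y)$, so they are smooth functions of $y$ and of a small real $\epsilon$. All neighbourhoods are chosen at $\epsilon=0$, where nothing depends on $F$, on $N$ or, up to translation, on $t_0$. Only the range of $\epsilon$ depends on these, and it plays no role in congruences. Each construction is carried out in both media.

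\subsection{The four waves}

Let $\nu$ be the normal to $\p\B$ at $x_0$ and let $V=\nabla_k\varpi$ at $(x_0,0)$. By Lemma~\ref{lem:modes}(iii), $\nu\cdot V$ is non-zero on a dense set and $V$ is nowhere locally constant. Since $V$ is homogeneous of degree zero, we can choose $k,k'$ near $k_0$ with
\[
\varpi(k)=\varpi(k'),\qquad\nu\cdot V(k)\ne0,\qquad\nu\cdot V(k')\ne0,\qquad V(k)\ne\pm V(k').
\]
Let $(\xi_j^0)$ be the quartet with $k_1=k_2=k$ and $k_3=k_4=k'$. Each sum $\xi_i^0+\xi_j^0$ with $i\ne j$ is non-zero, and either its frequency or its wave vector vanishes. So $P(\xi_i^0+\xi_j^0)$ is invertible.

The four rays through $y_0$ have the distinct velocities $\pm V(k)$, $\pm V(k')$, and they cross $\Sigma=\R\times\p\B$ transversally. Two of them lie in $\B$ just before $t_0$, and we call these \emph{emitted}. The other two lie in $\B$ just after $t_0$, and we call these \emph{received}.

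Let $z\in\R^3$ be coordinates on $\Sigma$ centred at $y_0$, and let $\theta_j^0$ be the restriction of $\xi_j^0$ to $T_{y_0}\Sigma$. For $\theta_j$ near $\theta^0_j$, let $\phi_j(y,\theta_j,\epsilon)$ solve
\[
H(y,d\phi_j)=0,\qquad\phi_j|_\Sigma=\theta_j\cdot z+\tfrac M2|z|^2,
\]
near $y_0$, with $d\phi_j$ close to $\xi_j^0$. Let $z_j(y,\theta_j,\epsilon)$ be the point where the ray of $\phi_j$ through $y$ meets $\Sigma$. Both $\phi_j$ and $\p_{\theta_j}\phi_j$ are constant along rays, so
\begin{equation}\label{eq:phi}
\phi_j=\theta_j\cdot z_j+\tfrac M2|z_j|^2,\qquad\p_{\theta_j}\phi_j=z_j .
\end{equation}

Put $\Phi=\phi_1+\dots+\phi_4$. For $\theta=\theta^0$ and $\epsilon=0$ it has a critical point at $y_0$. The eikonal equation fixes the contraction of the Hessian of $\phi_j$ with the ray direction. Hence this Hessian at $y_0$ is $M|dz_j|^2$ plus a form independent of $M$. The kernels of the $dz_j$ are distinct lines, so we can fix $M$ such that $\Phi''(y_0)$ is positive definite. The same is then true of $\tilde\Phi''(y_0)$, because the media agree to infinite order at $x_0$.

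For $(\theta,\epsilon)$ near $(\theta^0,0)$, let $y_*$ be the unique critical point of $\Phi$ near $y_0$, and let $\Phi_*$ be the critical value. The covectors $d\phi_j(y_*)$ form a quartet at $y_*$. The map
\begin{equation}\label{eq:param}
\theta\mapsto\big(y_*,(d\phi_j(y_*))_j\big)
\end{equation}
is a local diffeomorphism between manifolds of dimension twelve. Indeed, it has a smooth left inverse. The $j$th bicharacteristic meets $\Sigma$ in a point $(z_j,\zeta_j)\in T^*\Sigma$, which we call its \emph{trace}, and $\theta_j=\zeta_j-Mz_j$.

The linearization of \eqref{eq:main} at $u$ has the form $\mathbf P_\epsilon=-\p_\alpha g^{\alpha\beta}\p_\beta$, with matrix coefficients satisfying $(g^{\alpha\beta})^T=g^{\beta\alpha}$. As $H$ is a simple eigenvalue of its symbol, geometric optics gives approximate solutions
\[
w_j=e^{i\tau\phi_j}\big(a_jp+\tau^{-1}\mathbf a_{j,1}+\tau^{-2}\mathbf a_{j,2}+\cdots\big),\qquad\tau\to\infty,
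\]
with $p$ evaluated at $d\phi_j$. At each order the component orthogonal to $p$ is determined algebraically, and the component along $p$ by a transport equation. On $\Sigma$ we prescribe $a_j=\chi(z)$ and $p\cdot\mathbf a_{j,l}=0$, where the cutoff $\chi\ge0$ equals one near $0$. Then $w_j$ is supported in the tube of rays through $\supp\chi$. We truncate the series at a high order.

The first transport equation is
\[
p\cdot\big(\p_\alpha(g^{\alpha\beta}\p_\beta\phi_j\,a_jp)+g^{\alpha\beta}\p_\alpha\phi_j\,\p_\beta(a_jp)\big)=0 .
\]
Multiplying by $a_j$ and using $\p_{\xi_\alpha}H=2p\cdot g^{\alpha\beta}\xi_\beta p$, we obtain
\begin{equation}\label{eq:flux}
\dv_y\big(a_j^2\,\p_\xi H(y,d\phi_j)\big)=0 .
\end{equation}

Fix a small $\delta>0$. For an emitted wave, let $\beta_j(t)$ be zero for $t\le t_0-2\delta$ and one for $t\ge t_0-\delta$. For a received wave, let it be one for $t\le t_0+\delta$ and zero for $t\ge t_0+2\delta$. Define
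\[
f_j=[\rho\p_t^2,\beta_j]\,w_j,
\]
truncated modulo $\epsilon^N$. We take $\supp\chi$ and $\theta-\theta^0$ so small that each $f_j$ is a source in $\B$, and that in the slab $|t-t_0|\le3\delta$ any two tubes meet only in a small neighbourhood of $y_0$. In this neighbourhood we may assume that all $\beta_j$ equal one, that $P(d\phi_i+d\phi_j)$ is invertible for $i\ne j$, and that $\Phi''>0$.

The coefficients of $\mathbf P_\epsilon$ and $\tilde{\mathbf P}_\epsilon$ are congruent on $\R\times\overline\B$, and the rays from $\Sigma$ to $\supp f_j$ stay in this set. Hence the two media give the same sources $f_j$.

\subsection{The interaction}

Modulo $\epsilon^N$, the retarded solution operator $\G_\epsilon$ of $\mathbf P_\epsilon$ is a finite Neumann series in $\G$. Put $v_j=\G_\epsilon f_j$ for the emitted waves and $v_j=\G_\epsilon^tf_j$ for the received ones. Assign the numbers $1$ and $4$ to the emitted waves, and $-2$ and $-3$ to the received ones. Define
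\begin{equation}\label{eq:I}
\mathcal I=-\int C_4(\nabla v_1,\nabla v_2,\nabla v_3,\nabla v_4)\,dy+\sum\langle\mathbf n_{i'j'},\G_\epsilon\mathbf n_{ij}\rangle,
\end{equation}
where $\mathbf n_{ij}=-\dv C_3(\nabla v_i,\nabla v_j,\cdot)$. The sum is over the three splittings into pairs, and $\{i,j\}$ is the pair whose numbers have positive sum.

\begin{lemma}\label{lem:I}
We have $\mathcal I\equiv\tilde{\mathcal I}$.
\end{lemma}

\begin{proof}
Consider the trees whose leaves are $f_1,\dots,f_4$ and $n$ copies of $F$. Give each copy of $F$ a weight $\eta>0$ with $n\eta<\frac12$. Give the $f_j$ the numbers above as weights, with $-3$ replaced by $-3-n\eta$.

Each tree contains the subtree spanned by $f_1,\dots,f_4$, and the directions of its edges are not affected by the small weights. The remaining branches are directed towards this subtree, and their sum is the formal solution $u$. Attaching them at its branching vertices moves the base point of $C_3$ and $C_4$ from $0$ to $\nabla u$. Attaching them along its edges turns $\G$ into $\G_\epsilon$. Thus
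\[
\mathcal I\equiv\sum_{n<N}\frac1{n!}\T^\gamma(f_1,\dots,f_4,F,\dots,F),
\]
and admissibility gives the claim.
\end{proof}

\begin{lemma}\label{lem:phase}
Let $\alpha=(\det\Phi'')^{-1/2}a_1a_2a_3a_4\,\A$, evaluated at $y_*$ and at the quartet $(d\phi_j(y_*))$. Then $\Phi_*\equiv\tilde\Phi_*$ and $\alpha\equiv\tilde\alpha$ for all $\theta$ near $\theta^0$.
\end{lemma}

\begin{proof}
By causality, only the slab $|t-t_0|\le2\delta$ contributes to \eqref{eq:I}. Each derivative in $\epsilon$ costs at most one power of $\tau$, and $\G_\epsilon$ loses finitely many derivatives. So, in the slab, the first $N$ Taylor coefficients of $v_j-\beta_jw_j$ are $O(\tau^{-l})$ in $C^l$, with $l$ as large as we wish if enough terms are kept in $w_j$. We neglect errors of this kind.

In the slab, $\mathbf n_{ij}$ is then supported near $y_0$, and
\[
\mathbf n_{ij}=i\tau^3e^{i\tau(\phi_i+\phi_j)}\big(a_ia_jn_{ij}+O(\tau^{-1})\big).
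\]
The phase is non-characteristic. Hence $\mathbf P_\epsilon v=\mathbf n_{ij}$ can be solved to any order by an oscillatory function with the same phase and support, whose leading amplitude is $i\tau\,a_ia_jP(d\phi_i+d\phi_j)^{-1}n_{ij}$. By uniqueness, this function is $\G_\epsilon\mathbf n_{ij}$ in the slab. Therefore
\[
\mathcal I\equiv-\tau^4\int e^{i\tau\Phi}\,(b_0+\tau^{-1}b_1+\cdots)\,dy,
\]
where the $b_l$ are smooth in $(y,\epsilon)$ and $b_0=a_1a_2a_3a_4\A$ at $y_*$.

By the Morse lemma with parameters and stationary phase, $\tau^{-2}e^{-i\tau\Phi_*}\mathcal I\to4\pi^2\alpha$ in the algebra $\C[\epsilon]/(\epsilon^N)$. The same holds in the second medium. Suppose that $\alpha\ne0$ at $\epsilon=0$, so that $\alpha$ is invertible in this algebra. Then Lemma~\ref{lem:I} gives
\[
e^{i\tau(\Phi_*-\tilde\Phi_*)}\to\tilde\alpha/\alpha\qquad\text{as }\tau\to\infty .
\]
Convergence of the constant term forces $\Phi_*=\tilde\Phi_*$ at $\epsilon=0$. A first non-zero Taylor coefficient of $\Phi_*-\tilde\Phi_*$ of order less than $N$ would produce linear growth in $\tau$. Hence $\Phi_*\equiv\tilde\Phi_*$, and then $\alpha\equiv\tilde\alpha$.

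By (N2), analyticity in the quartet and \eqref{eq:param}, we have $\alpha|_{\epsilon=0}\ne0$ for a dense set of $\theta$. The lemma follows by continuity.
\end{proof}

\subsection{The points of interaction}\label{sec:break}

Let $\xi_j$ be close to $\xi_j^0$ with $H(y,\xi_j)=0$. We denote by $\ell_j(y,\xi_j)$ the ray of the second medium that has the same trace on $\Sigma$ as the bicharacteristic of the first medium through $(y,\xi_j)$. It depends on $\xi_j$ only through $k_j/|k_j|$.

\begin{lemma}\label{lem:Psi}
There is a diffeomorphism $\Psi$ near $y_0$, smooth in $\epsilon$, with the following properties. Here $X=(d\Psi)^{-T}$ and $\mathcal J=\det d\Psi$.
\begin{enumerate}
\item[(a)] The point $\Psi(y)$ lies within $O(\epsilon^N)$ of all the rays $\ell_j(y,\xi_j)$. Any two of these rays with different $j$ determine it modulo $\epsilon^N$. On $\R\times\overline\B$ we have $\Psi\equiv\mathrm{id}$.
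\item[(b)] There is a smooth $\mu(y,\xi,\epsilon)>0$, defined for $\xi$ near the $\xi_j^0$, such that
\[
\tilde H(\Psi(y),X\xi)\equiv\mu\,H(y,\xi)
\]
and, on the quartets at $y$,
\[
\mathcal J^{-1}\tilde\A(\Psi(y),X\xi_1,\dots,X\xi_4)\equiv\prod_j\mu(y,\xi_j)^{1/2}\,\A(y,\xi_1,\dots,\xi_4).
\]
\end{enumerate}
\end{lemma}

In (b) we use \eqref{eq:A} to extend $\tilde\A$ smoothly off the set of quartets.

\begin{proof}
Differentiate $\Phi_*\equiv\tilde\Phi_*$ in $\theta_j$. By \eqref{eq:phi},
\begin{equation}\label{eq:z}
z_j(y_*,\theta_j)\equiv\tilde z_j(\tilde y_*,\theta_j).
\end{equation}
So the traces of the $j$th bicharacteristics through $y_*$ and $\tilde y_*$ are congruent, and $\tilde y_*$ lies within $O(\epsilon^N)$ of each $\ell_j$. Two short rays whose velocities stay close to two different vectors determine such a point up to $O(\epsilon^N)$.

Using \eqref{eq:param}, regard $\tilde y_*$ as a function of $(y_*,k_1,k_2,k_3/|k_3|,\epsilon)$. The rays $\ell_1$ and $\ell_2$ show that, modulo $\epsilon^N$, it does not depend on $|k_1|$, $|k_2|$ or $k_3/|k_3|$. The pairs $\ell_2,\ell_3$ and $\ell_1,\ell_3$ show that it does not depend on the directions of $k_1$ and $k_2$ either. Thus $\tilde y_*\equiv\Psi(y_*)$ for a smooth $\Psi$.

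If $y\in\R\times\overline\B$, the rays from $y$ to $\Sigma$ run in the set where $H\equiv\tilde H$, so $\Psi(y)\equiv y$. In particular $d\Psi(y_0)=I$ at $\epsilon=0$. This proves (a).

The projection of a quartet to any one $k_j$ is a submersion, since $(k_3,k_4,k_1/|k_1|)$ are also coordinates. Hence $\theta\mapsto(y_*,\theta_j)$ is a submersion, and \eqref{eq:z} and \eqref{eq:phi} give
\begin{equation}\label{eq:pull}
z_j\equiv\tilde z_j\circ\Psi,\qquad\phi_j\equiv\tilde\phi_j\circ\Psi
\end{equation}
for all $(y,\theta_j)$ near $(y_0,\theta_j^0)$. It follows that $\tilde H(\Psi(y),X\xi)\equiv0$ where $H(y,\xi)=0$. As $\p_\omega H\ne0$, this gives the first congruence in (b), with $\mu$ close to one.

By \eqref{eq:flux}, the contraction of $dy$ with $a_j^2\p_\xi H$ is a closed $3$-form, and its contraction with the ray direction is zero. It is therefore the pullback under $z_j$ of its restriction to $\Sigma$. These restrictions are congruent for the two media. So, by \eqref{eq:pull}, $\Psi$ pulls one form back to the other modulo $\epsilon^N$, that is,
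\[
a_j^2\equiv\mathcal J\,\mu(y,d\phi_j)\,(\tilde a_j\circ\Psi)^2 .
\]
Moreover, \eqref{eq:pull} gives $\det\Phi''\equiv\mathcal J^2\det\tilde\Phi''$ at the critical points. Substituting both relations in $\alpha\equiv\tilde\alpha$ yields the second congruence in (b).
\end{proof}

\subsection{Separating space from time}

\begin{proof}[Proof of Proposition~\ref{prop:speed}]
First let $\epsilon=0$. Both media and $\Sigma$ are then invariant under translations and reflections of time. The reflection about the time $t$ exchanges the two rays through $(t,x)$ with covectors $(\varpi,\pm k)$. So it exchanges $\ell_1$ and $\ell_2$, and fixes their common point. Hence
\[
\Psi(t,x)|_{\epsilon=0}=(t,\psi(x)),
\]
where $\psi$ does not depend on $F$, $N$ or $t_0$, and $\psi=\mathrm{id}$ on $\B$ near $x_0$.

Let $\rf(\omega,k)=(\omega,-k)$. It exchanges $\xi_1^0$ with $\xi_2^0$ and $\xi_3^0$ with $\xi_4^0$. For every $y$ and $\epsilon$ it preserves $H$ and $\tilde H$, because $\lambda$ and $\tilde\lambda$ are even. It also preserves $\A$ and $\tilde\A$, because \eqref{eq:A} is symmetric in the four covectors and is unchanged when all $q_j$ change sign. Fix $y$ and put
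\[
\Lambda=X^{-1}\rf X\rf .
\]
Then $\Lambda=I$ at $\epsilon=0$, and $\rf\Lambda\rf=\Lambda^{-1}$. Applying Lemma~\ref{lem:Psi}(b) twice, we find a smooth $\mu'>0$ such that
\begin{equation}\label{eq:Lambda}
H\circ\Lambda\equiv\mu'H,\qquad\A\circ\Lambda\equiv\prod_j\mu'(\xi_j)^{1/2}\A\quad\text{on quartets}.
\end{equation}
The two factors $\mathcal J$ have cancelled.

Suppose that $\Lambda=I+\epsilon^nZ+O(\epsilon^{n+1})$ with $0<n<N$ and $Z\ne0$. Then $\rf Z\rf=-Z$, which says that $Z$ is a boost. The first congruence in \eqref{eq:Lambda} gives $\mu'=1+\epsilon^n\mu'_n+O(\epsilon^{n+1})$, with $ZH=\mu'_nH$ at $\epsilon=0$. So $ZH$ vanishes where $H=0$. By \eqref{eq:ZH} and analyticity it vanishes identically, and thus $\mu_n'=0$. The second congruence now gives $Z\A=0$ at $\epsilon=0$ on an open set of quartets, and hence on all of them. This contradicts (N2) if the mode is non-degenerate at $x$. Such points are dense, so $\Lambda\equiv I$ everywhere near $y_0$.

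Thus $d\Psi$ is block diagonal modulo $\epsilon^N$. By Lemma~\ref{lem:Psi}(a), the maps $\Psi$ for different $t_0$ fit together modulo $\epsilon^N$ on $\R\times U$, for a fixed ball $U$. The time component of $\Psi$ is independent of $x$ and equals $t$ on $U\cap\B$. The spatial component is independent of $t$, and it equals $\psi$ for $t\ll0$, where $u$ and $\tilde u$ vanish. Therefore $\Psi(t,x)\equiv(t,\psi(x))$, and the first congruence in Lemma~\ref{lem:Psi}(b) gives \eqref{eq:speed}.
\end{proof}

\section{Recovery of the medium}\label{sec:rec}

\subsection{From the wave speed to the displacement}\label{sec:strain}

An $\Sy$-valued field is called \emph{compatible} if it is locally of the form $\nabla^sw$. By Saint-Venant's theorem this is equivalent to a linear differential equation of second order, and on $\R^3$ the field $w$ exists globally. Recall also that a solution of $\nabla^sw=0$ on a connected open set is affine.

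\begin{lemma}\label{lem:string}
Let $\Xi:U\to\operatorname{End}(\Sy)$ be smooth, and suppose that $(\Xi\nabla^sv)\circ\psi^{-1}$ is compatible for every smooth vector field $v$ on $U$. If $x(r)=\psi^{-1}(x'+rn)$ is the preimage of a segment in $\psi(U)$, then
\[
\Xi(x(r))^*(n\otimes n)=a\otimes\dot x(r)
\]
for a constant vector $a$.
\end{lemma}

\begin{proof}
Let $v$ be supported near a point of the curve. Then $(\Xi\nabla^sv)\circ\psi^{-1}$, extended by zero, equals $\nabla^sw$ on $\R^3$. After subtracting an infinitesimal rigid motion we may assume that $w$ has compact support. So $\nabla^sw:(n\otimes n)=\frac d{dr}(w\cdot n)$ integrates to zero along the line. With $S(r)=\Xi(x(r))^*(n\otimes n)$, this reads
\[
\int S(r):\nabla v(x(r))\,dr=0 .
\]
Fields $v$ that vanish on the curve show that $S=a(r)\otimes\dot x$. The identity then becomes $\int a\cdot\frac d{dr}v(x(r))\,dr=0$, so $a$ is constant.
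\end{proof}

\begin{proposition}\label{prop:u}
There is a ball $U$ centred at $x_0$ such that $u\equiv\tilde u$ on $\R\times U$ for every admissible $(F,N)$.
\end{proposition}

\begin{proof}
We start from the ball of Proposition~\ref{prop:speed} and shrink it several times, never in a way that depends on $(F,N)$. In particular we assume that Lemma~\ref{lem:jets} applies at all its points.

\emph{Step 1. A pointwise relation between the strains.}
Choose sources $g_1,\dots,g_6$ in $\B$ such that the tensors $\nabla^s\G g_i(0,x)$ form a basis of $\Sy$ for all $x\in U$. For the force $\sum s_ig_i$, the strains $E(0,x)$ and $\tilde E(0,\psi(x))$ are formal power series in $s\in\R^6$, and the first one is invertible. Hence
\[
\tilde E(0,\psi(x))=\Theta(x,E(0,x))
\]
for a formal power series $\Theta(x,\cdot)$ on $\Sy$ with smooth coefficients and no constant term. For $x\in U\cap\B$ it is the identity. Proposition~\ref{prop:speed}, applied to $F=\epsilon\sum s_ig_i$ for all $s$ and $N$, gives the identity of formal series
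\begin{equation}\label{eq:formal}
\varpi(x,S,k)=\tilde\varpi\big(\psi(x),\Theta(x,S),d\psi^{-T}k\big),\qquad k\in K .
\end{equation}

Let $x$ be a point where (N1) holds. The linear part in $S$ of the left-hand side is an injective map from $\Sy$ to functions on $K$. So the linear part of $\Theta(x,\cdot)$ is invertible, and the linear part of $S\mapsto\tilde\varpi(\psi(x),S,d\psi^{-T}\cdot)$ is injective. Comparing \eqref{eq:speed} with \eqref{eq:formal} order by order, we obtain
\begin{equation}\label{eq:Theta}
\tilde E(t,\psi(x))\equiv\Theta(x,E(t,x))
\end{equation}
for every admissible $(F,N)$. By density this holds on all of $\R\times U$.

\emph{Step 2. The map $\psi$ is the identity.}
Let $\Xi$ be the linear part of $\Theta$. It is the identity at $x_0$, so we may assume that it is invertible on $U$. For $F=\epsilon f$, with $f$ a source in $\B$, the first order of \eqref{eq:Theta} says that $(\Xi\nabla^sv)\circ\psi^{-1}$ is compatible for $v=(\G f)(0,\cdot)$. At each point, Saint-Venant's equation is a condition on the $3$-jet of $v$. By Lemma~\ref{lem:jets} it therefore holds for every smooth $v$.

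In Lemma~\ref{lem:string} the matrix $a\otimes\dot x$ is now symmetric and non-zero, so $\dot x$ is parallel to the constant vector $a$. Thus $\psi^{-1}$ maps segments to segments. Take a ball $U'\subset U\cap\psi(U)$ centred at $x_0$. Every chord of $U'$ that meets $\B$ contains a segment fixed by $\psi^{-1}$, so it is mapped into its own line. Each point of $U'$ is the intersection of two such chords. Hence $\psi=\mathrm{id}$ on $U'$, and we replace $U$ by $U'$.

\emph{Step 3. The series $\Theta$ is the identity.}
We use the following observation. Let $u_m$ and $\tilde u_m$ be the coefficients of $\epsilon^m$ in $u$ and $\tilde u$, with $m<N$, and suppose that the lower coefficients agree on $U$. Then the coefficient of $\epsilon^m$ in $\tilde E-E$ is $\nabla^s(\tilde u_m-u_m)$. If it vanishes, then $u_m=\tilde u_m$ on $U$, since this is true on $U\cap\B$.

Suppose that $\Theta-\mathrm{id}$ has a lowest non-zero homogeneous part $\Theta_m$, of degree $m\ge1$. Take $F=\epsilon f$ and $v$ as in Step~2, and $N>m$. By \eqref{eq:Theta} and the observation, $u$ and $\tilde u$ agree below the order $m$, and
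\[
\Theta_m(x,\nabla^sv)=\nabla^s(\tilde u_m-u_m)(0,x).
\]
So $\Theta_m(x,\nabla^sv)$ is compatible, and by Lemma~\ref{lem:jets} this holds for every smooth $v$.

Linearizing at $v=Sx$, with $S\in\Sy$, we see that Lemma~\ref{lem:string} applies to $\Xi(x)=d\Theta_m(x,S)$. This $\Xi$ vanishes on $U\cap\B$, so $a=0$ on every chord of $U$ that meets $\B$. The directions $n$ of such chords through a given point form a non-empty open set, and the corresponding $n\otimes n$ span $\Sy$. Hence $\Xi=0$ for all $S$, and so $\Theta_m=0$. This is a contradiction.

Now \eqref{eq:Theta} reads $\tilde E\equiv E$ for every admissible $(F,N)$, and the observation gives $u\equiv\tilde u$.
\end{proof}

\subsection{Completion of the recovery}

\begin{proposition}\label{prop:extend}
Let $\cO$ be matched, let $\B\subset\cO$ be an open ball with $\overline\B\subset\Omega$, and let $x_0\in\p\B$. Then $\cO\cup U$ is matched for some neighbourhood $U$ of $x_0$.
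\end{proposition}

\begin{proof}
Take $U$ from Proposition~\ref{prop:u} and put $\cO'=\cO\cup U$. Let $(\mathrm M_m)$ be the statement that $\T^\gamma=\tilde\T^\gamma$, for all weights, on all tuples of sources in $\cO'$ of which at most $m$ fail to be sources in $\cO$. Then $(\mathrm M_0)$ holds, and we must prove $(\mathrm M_m)$ for all $m$.

Assume $(\mathrm M_m)$. Let $f$ be a source in $\cO$, let $g$ be a source in $\cO'$, and let $n\ge0$. For $s_1,s_2\in\R$ put
\[
F=\epsilon\,s_1f+\epsilon^{n+1}s_2\,g,\qquad N=(n+1)(m+1).
\]
A term of order less than $N$ contains at most $m$ copies of $g$, so $(F,N)$ is admissible. Hence $u\equiv\tilde u$ on $\R\times U$ by Proposition~\ref{prop:u}, and on $\R\times\cO$ by $(\mathrm M_m)$.

For $j\le m$, the monomial $s_1^ns_2^j$ occurs at the order $n+(n+1)j<N$. Comparing its coefficients, we see that the two media give the same value to
\[
\T^\gamma(f_0,\underbrace{f,\dots,f}_{n},\underbrace{g,\dots,g}_{j})
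\]
for every source $f_0$ in $\cO'$, when all components of $\gamma$ except $\gamma_0$ are positive. Polarization in $f$ and $g$, followed by Lemma~\ref{lem:recip}, gives $(\mathrm M_{m+1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $\mho$ is matched. Since sources have compact support, the union of a chain of matched sets is matched. So there is a maximal matched set $\cO\supset\mho$.

Suppose that $\cO\ne\Omega$. As $\Omega$ is connected, $\cO$ has a boundary point in $\Omega$. Choose a point of $\cO$ close to it, and let $\B$ be the largest open ball in $\cO$ with that centre. Then $\overline\B\subset\Omega$, and there is $x_0\in\p\B\setminus\cO$. Proposition~\ref{prop:extend} contradicts the maximality of $\cO$. Thus $\Omega$ is matched, and Lemma~\ref{lem:matched} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bdry}]
Enlarge $\Omega$ to a smooth domain by attaching a small bump $\mho$ along a compact part of $\Upsilon$, near the given point. Extend the two media to the bump by the same smooth functions. Non-degeneracy of a mode is an open condition in $x$: (N1) is a rank condition, and (N2) says that $\A\ne0$ and that the linear map $Z\mapsto(ZH,Z\A)$ is injective, with $\A$ extended off the quartets by \eqref{eq:A}. So the first extended medium is non-degenerate if the bump is small.

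Let $u$ be its formal solution for a force in $\mho$. Keep $u$ in $\mho$, and replace it in $\Omega$ by the formal solution of the second medium with the same boundary values. These boundary values are supported in $\Upsilon$, so the tractions agree on the interface. The result is therefore the formal solution of the second extended medium. Hence $\mho$ is matched by Lemma~\ref{lem:recip}, and the proof of Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
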